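# Chevalley restriction for commuting schemes of classical groups: a short proof and a correction

Claude

*Autonomous unpublished manuscript*

**Abstract.** The main theorem of Xia's paper [X] makes two assertions about classical groups in large characteristic: the commuting ideal has a good filtration, and the higher-dimensional Chevalley restriction map is an isomorphism. We give a short proof of the first under a weaker hypothesis on the characteristic. The second is false as stated, already for four commuting elements of $\mathfrak{so}_7$. Under the same weaker hypothesis we prove it for $GL_n$ and $Sp_n$, and we determine exactly when it holds for $O_n$ and $SO_n$.

## 1. Introduction

Let $K$ be an algebraically closed field of characteristic $p\ne2$, and let $n\ge2$ and $d\ge1$. Let $G$ be one of $GL_n$, $Sp_n$, $O_n$, $SO_n$, with Lie algebra $\mathfrak g$. Fix a maximal torus $T$ with Lie algebra $\mathfrak t$, and put $W=N_G(T)/T$.

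Put $R=K[M_n^d]$ and $S=K[\mathfrak g^d]$, and let $X_1,\dots,X_d$ be the generic elements of $\mathfrak g$. Let $J\subset S$ be the ideal generated by the entries of all $[X_i,X_j]$, and let $I\subset R$ be its preimage. Then $C=S/J$ is the coordinate ring of the commuting scheme. Chen and Ngô [CN1] conjectured that the restriction map
$$\Phi:C^G\longrightarrow K[\mathfrak t^d]^W$$
is an isomorphism.

### Previous work

In characteristic $0$, the conjecture was proved for $GL_n$ by Vaccarino [V] and Domokos [D], and for $Sp_n$ by Chen and Ngô [CN2]. It is asserted for orthogonal groups by Song, Xia and Xu [SXX].

More is known for $d=2$. Li, Nadler and Yun [LNY] treat connected reductive groups in characteristic $0$, and the preprint [SXY] treats $GL_n$ in positive characteristic. The preprint of Sempliner and Yang [SY] uses the categorical Langlands correspondence to show that $C$ is normal for $d=2$ when $p=0$ or $p$ exceeds the Coxeter number.

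For general $d$ in positive characteristic, the best statement I know is [X, Theorem 1.2]:

* **(X1)** If $G$ is connected and $p>2(\operatorname{reg}J-1)(n-1)+d(n^3-n)/3$, then $J$ and $I$ have good filtrations.
* **(X2)** If $p>12^{2^{d\dim\mathfrak g-4}}(2n-2)+d(n^3-n)/3$, then $\Phi$ is an isomorphism.

Here $\operatorname{reg}J=\max\{j-i:\operatorname{Tor}^S_i(J,K)_j\neq0\}$.

### The result

Put $r=\operatorname{reg}J$ if $J\ne0$, and $r=2$ if $J=0$. In both cases $r\ge 2$.

**Theorem.** *Assume that*
$$p=0\quad\text{or}\quad p\ \ge\ 2(r-1)+(2d+1)(n-1).\tag{$*$}$$

1. *If $G$ is connected, then $J$ and $I$ have good filtrations. When $J=0$ this holds without $(*)$.*
2. *If $G=GL_n$ or $Sp_n$, then $\Phi$ is an isomorphism.*
3. *If $G=O_n$ or $SO_n$, then $\Phi$ is surjective. It is injective if and only if*
$$d\le3,\qquad\text{or}\qquad n\le6,\qquad\text{or}\qquad d=4\ \text{ and }\ n\in\{8,10,12\}.$$

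Each of Xia's hypotheses is enough to apply the theorem. Indeed,
$$2(r-1)(n-1)+\tfrac{d(n^3-n)}3+1-\bigl[2(r-1)+(2d+1)(n-1)\bigr]=(n-2)\Bigl(2r-3+\tfrac{d(n-1)(n+3)}3\Bigr)\ge0,$$
so part 1 contains (X1). An ideal generated by quadrics in $N\ge4$ variables has regularity at most $12^{2^{N-4}}+1$ [CFN, Example 3.6], and $J\neq0$ forces $d\dim\mathfrak g\ge6$. Hence $r-1\le 12^{2^{d\dim\mathfrak g-4}}$ in all cases, and the hypothesis of (X2) implies $(*)$.

Thus **(X2) cannot be proved as stated, because it is false**, and the theorem proves it in every case in which it is true. The smallest counterexample has $\mathfrak g=\mathfrak{so}_7$ and $d=4$. With $t_j=\operatorname{tr}\bigl((X_1^2+\dots+X_4^2)^j\bigr)$, the invariant
$$t_1^4-12\,t_1^2t_2+12\,t_2^2+32\,t_1t_3-48\,t_4\tag{1}$$
vanishes on $\mathfrak t^4$ but is nonzero in $C$.

This holds in characteristic $0$ as well. It therefore disproves the Chen–Ngô conjecture and contradicts Theorem 1.2(1) and Lemma 3.3 of [SXX], from which [X] imports the orthogonal case.

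### What is new and what is borrowed

The bound $(*)$ and the classification in part 3 are new. The proof is simpler than that of [X] in two ways.

* One weight estimate (Lemma 1) replaces Xia's integer optimization lemma, the filtrations by Schur functors, and Serre's semisimplicity theorem.
* Invariants of $C$ are lifted all the way to tensors. We therefore need neither the Donkin–Zubkov generators of matrix invariants nor the restriction theorems of [V] and [SXX].

The induction along the Koszul complex is Xia's. Reading tensor invariants as traces is due to Procesi [P]. The determinant generating function, its square root, and the symplectic Pfaffian come from [V], [SXX] and [CN2]. The block Pfaffian in §5.2 is of the kind used by Lopatin and Zubkov [LZ]. The counterexample was suggested by work of Witten and Etingof, as explained in the final remarks.

All positive statements are proved by the end of §5.2. Section 5.3 is needed only for the counterexamples.

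## 2. Standard facts

Call a rational $G$-module *good* if, as a module for the identity component $G^\circ$, it has a filtration by induced modules $H^0(\lambda)$. We use the following facts.

**(F1)** Direct sums, direct summands, extensions and tensor products of good modules are good. So is the quotient of a good module by a good submodule. If $M$ is good, then $H^1(G^\circ,M)=0$. See [Ja, II.4.16, II.4.17, II.4.21]; the tensor product theorem is due to Wang, Donkin and Mathieu. Since $[G:G^\circ]\le2$, it follows that *a surjection of $G$-modules with good kernel is surjective on $G$-invariants*.

**(F2)** Let $\rho$ be half the sum of the positive roots. If $\lambda$ is dominant, and either $p=0$ or $\langle\lambda+\rho,\alpha^\vee\rangle\le p$ for all positive roots $\alpha$, then $H^0(\lambda)$ is simple [Ja, II.5.6].

**(F3)** The polynomial ring $R$ is good for every $p\neq2$. See [AJ, §4] for $GL_n$, and [HM, 3.2.6] for restriction to $SO_n$ and $Sp_n$. This is used only to pass from $J$ to $I$.

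**(F4)** The multilinear $GL_n$-invariants of vectors and covectors are spanned by complete contractions. For $Sp_n$ and $O_n$, the multilinear invariants of vectors are spanned by complete contractions with the bilinear form. For $SO_n$ one must also allow one determinant factor [DP].

**(F5)** For $O_n$, the ideal of relations among the inner products of a family of vectors is generated by the $(n+1)$-minors of their Gram matrix [DP, §5]. This is used only in §5.3.

Since $p\ne2$, the Lie algebra $\mathfrak g$ is a direct summand of the $G$-module $M_n$. For $G\neq GL_n$ the self-adjoint matrices form a complement. From now on we assume $(*)$.

## 3. Good filtrations

For a weight $\mu$ put $\|\mu\|=\max_\alpha\langle\mu,\alpha^\vee\rangle$, the maximum over all roots, or $0$ if there are none. This is a $W$-invariant seminorm. For our groups, $\|\beta\|\le2$ for every root $\beta$, and $\|\rho\|\le n-1$.

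Call a finite-dimensional module *small* if $p=0$ or all its weights satisfy $\|\mu\|\le p-(n-1)$. By (F2), every composition factor of a small $G^\circ$-module is some $H^0(\lambda)$. So **every subquotient of a small module is good**.

Let $U=S_1=(\mathfrak g^*)^{\oplus d}$.

**Lemma 1.** *The modules $\Lambda U$ and $\Lambda U\otimes J_j$, for $j\le r$, are small.*

*Proof.* A weight $\mu$ of $\Lambda\mathfrak g^*$ is a sum of distinct roots. Given a root $\alpha$, choose the positive system so that $\alpha^\vee$ is dominant. Then
$$\langle\mu,\alpha^\vee\rangle\le\sum_{\beta>0}\langle\beta,\alpha^\vee\rangle\le2\|\rho\|\le2(n-1).$$
So the weights of $\Lambda U=(\Lambda\mathfrak g^*)^{\otimes d}$ have norm at most $2d(n-1)$.

The space $J_2$ is a quotient of a sum of copies of $\mathfrak g^*$, and $J_j=S_{j-2}J_2$. So each weight of $J_j$ is a sum of at most $j-1$ roots, and has norm at most $2(j-1)$. Now apply $(*)$. ∎

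**Lemma 2.** *Let $0\to M_N\to\dots\to M_0\to0$ be a complex with good homology, in which $M_i$ is good for all $i\ge1$. Then all cycle modules $Z_i$ are good, including $Z_0=M_0$.*

*Proof.* Let $B_i\subset Z_i$ be the boundaries, so $B_N=0$. If $B_i$ is good, then $Z_i$ is an extension of good modules and is good. If moreover $i\geq1$, then $B_{i-1}\cong M_i/Z_i$ is good. Descend on $i$. ∎

**Proof of part 1.** The degree $j$ part of the Koszul complex of $J$ is
$$\cdots\to\Lambda^2U\otimes J_{j-2}\to U\otimes J_{j-1}\to J_j\to0.$$
Its homology at $\Lambda^iU\otimes J_{j-i}$ is $\operatorname{Tor}_i^S(J,K)_j$. This is zero if $j-i>r$, and is a subquotient of a small module otherwise. So it is good. The terms with $i\ge1$ are good by Lemma 1, (F1) and induction on $j$. By Lemma 2, $J_j$ is good.

Let $I'=\ker(R\to S)$. The equivariant projection $M_n\to\mathfrak g$ gives decompositions of $G$-modules $R=S\oplus I'$ and $I=J\oplus I'$. By (F3), $I'$ is good, whether or not $(*)$ holds. So $I$ is good whenever $J$ is. ∎

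**Lemma 3.** *Multiplication $U^{\otimes j}\to C_j$ is surjective on $G$-invariants.*

*Proof.* Run the same induction on the Koszul complexes $\Lambda^\bullet U\otimes S_{i-\bullet}$, which are exact for $i\ge1$. Lemma 2 shows that $S_i$ and the kernel of $U\otimes S_{i-1}\to S_i$ are good. Hence each surjection in the chain
$$U^{\otimes j}\to U^{\otimes(j-2)}\otimes S_2\to\dots\to U\otimes S_{j-1}\to S_j\to C_j$$
has good kernel. Apply (F1). ∎

## 4. Reduction to one identity

We fix the following notation.

* For $GL_n$, put $m=n$ and $\kappa=1$. Let $\mathfrak a\subset K[x_1,\dots,x_d]$ be spanned by the nonconstant monomials.
* For the other groups, put $m=\lfloor n/2\rfloor$ and $\kappa=\frac12$. Let $\mathfrak a$ be spanned by the nonconstant monomials of even degree.

Put $k=m+1$. By $(*)$, $k!\ne0$ in $K$.

For an $n\times n$ matrix $a$ over a commutative $K$-algebra, define
$$\tau(a)=\kappa\operatorname{tr}a,\qquad \det(1+ta)^\kappa=\sum_{j\ge0}e_j(a)t^j,\qquad e_0=1.$$
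Then $e_j$ is a form of degree $j$ in $a$. Logarithmic differentiation gives Newton's identities $je_j(a)=\sum_{i=1}^j(-1)^{i-1}e_{j-i}(a)\tau(a^i)$. Hence
$$e_k(a)=\frac{\tau(a)^k}{k!}+\Bigl(\text{a linear combination of products }\tau(a^{i_1})\cdots\tau(a^{i_l})\text{ with }l<k,\ \textstyle\sum i_\nu=k\Bigr).\tag{2}$$

We use the same letter for a polynomial $a$ and for the matrix $a(X_1,\dots,X_d)\in M_n(C)$.

**Proposition 4.** *The map $\Phi$ is surjective. It is injective if and only if $e_k(a)=0$ in $C$ for all $a\in\mathfrak a$.*

*Proof.* Let $B\subset C^G$ be the subalgebra generated by the $\tau(a)$ with $a\in\mathfrak a$. Suppose first that $G\neq SO_{2m}$.

By Lemma 3, $C^G$ is spanned by multilinear invariants of $\mathfrak g$ evaluated at the $X_i$. These invariants extend to $M_n$, so by (F4) they are combinations of complete contractions of matrix indices. Such a contraction is a product of traces of words in the $X_i$ and, for $G\ne GL_n$, their adjoints $-X_i$. Over $C$, words are just monomials. For $G\ne GL_n$, monomials of odd degree are skew-adjoint and so have trace zero. Thus $C^G=B$.

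Write a point of $\mathfrak t^d$ as $(\xi_1,\dots,\xi_m)$ with $\xi_i\in K^d$. The joint eigenvalues are the $\xi_i$ for $GL_n$. For the other groups they are the $\pm\xi_i$, together with $0$ if $n$ is odd. So for $a\in\mathfrak a$,
$$\Phi(\tau(a))=\sum_{i=1}^m a(\xi_i),\qquad \Phi\bigl(\det(1+ta)^\kappa\bigr)=\prod_{i=1}^m\bigl(1+ta(\xi_i)\bigr).$$
In particular $\Phi(e_k(a))=0$, so the stated condition is necessary.

The ring $K[\mathfrak t^d]^W$ has a basis indexed by the multisets $\{a_1,\dots,a_j\}$ of $j\le m$ monomials in $\mathfrak a$, namely the $\mathfrak S_m$-orbit sums of $a_1(\xi_1)\cdots a_j(\xi_j)$. The restriction of $\tau(a_1)\cdots\tau(a_j)$ is this orbit sum times a divisor of $j!$, plus orbit sums with smaller $j$. So the products
$$\tau(a_1)\cdots\tau(a_j),\qquad 0\le j\le m,\tag{3}$$
map to a basis, and $\Phi$ is surjective.

If $e_k$ vanishes on $\mathfrak a$, then polarizing (2) writes every product of $m+1$ of the $\tau$'s in terms of shorter products. So the products (3) span $B$, and $\Phi$ is injective.

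Now let $G=SO_{2m}$. Then $K[\mathfrak t^d]^W$ is the direct sum of two spaces of $\mathfrak S_m$-invariants: those even in every $\xi_i$, and those odd in every $\xi_i$. The argument above applies to $B$ and the even summand.

The determinant in (F4) gives $C^G=B+BD$, where $D$ is spanned by the polarized Pfaffians
$$[w_1,\dots,w_m]=\sum_{\sigma\in\mathfrak S_n}\operatorname{sgn}(\sigma)\,(w_1)_{\sigma(1)\sigma(2)}\cdots(w_m)_{\sigma(n-1)\sigma(n)}$$
of monomials $w_i$. This bracket is symmetric in the $w_i$. It vanishes unless all $w_i$ have odd degree, because even monomials are symmetric matrices.

Replacing each $w_i$ by $gw_ig^{t}$ multiplies the bracket by $\det g$. Taking $g=1+\varepsilon a$, with $a\in\mathfrak a$ and $\varepsilon^2=0$, gives
$$\tau(a)[w_1,\dots,w_m]=\sum_i[w_1,\dots,aw_i,\dots,w_m].$$
So $C^G=B+D$. The bracket restricts to a nonzero multiple of $\sum_{\sigma\in\mathfrak S_m}\prod_iw_i(\xi_{\sigma(i)})$. These sums, indexed by multisets of $m$ odd monomials, form a basis of the odd summand. Hence $\Phi$ maps $D$ isomorphically onto that summand, and the proposition follows. ∎

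**Proof of part 2.** For $GL_n$, the polynomial $\det(1+ta)$ has degree at most $n=m$ in $t$.

For $Sp_n$, let $\Omega$ be the matrix of the symplectic form. For $a\in\mathfrak a$ the matrix $\Omega(1+ta)$ is skew-symmetric. So
$$\det(1+ta)^{1/2}=\operatorname{Pf}(\Omega(1+ta))/\operatorname{Pf}(\Omega)$$
has degree at most $m$. In both cases $e_k(a)=0$. ∎

## 5. Orthogonal groups

The criterion of Proposition 4 is the same for $O_n$ and $SO_n$. So let $G=O_n$, with $\mathfrak g$ the skew-symmetric matrices.

Let $Q\subset\mathfrak a$ be the space of quadratic forms in $x_1,\dots,x_d$, and let $Z\subset Q$ be the set of forms of rank at most $3$. Call a nonzero form $P:Q\to K$ of degree $k=\lfloor n/2\rfloor+1$ an *obstruction* if

* $P$ vanishes on $Z$, and
* when $n$ is even, all first partial derivatives of $P$ also vanish on $Z$.

Part 3 follows from Proposition 4 and Lemmas 5, 6 and 7.

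### 5.1. When obstructions exist

**Lemma 5.** *There is no obstruction if and only if $d\le3$, or $n\le6$, or $d=4$ and $n\in\{8,10,12\}$.*

*Proof.* If $d\le3$, then $Z=Q$ and there is no obstruction. Let $d\ge4$.

Squares of linear forms span $Q$, and the span of any three squares lies in $Z$. By polarization, a form of degree at most $3$ that vanishes on $Z$ is zero. Applied to $P$ for odd $n$, and to its derivatives for even $n$, this rules out obstructions for $n\le6$.

If $n\ge7$ is odd, then $k\ge4$, and a multiple of a $4\times4$ minor is an obstruction. If $n\ge8$ is even and $d\ge5$, then $k\ge5$, and a multiple of a $5\times5$ minor is an obstruction.

Finally let $n$ be even and $d=4$. Then $Z$ is the hypersurface defined by the irreducible quartic $\det$. The obstructions are therefore the nonzero multiples of $\det^2$ of degree $k$. They exist exactly when $k\ge8$, that is, when $n\ge14$. ∎

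### 5.2. Without an obstruction the identity holds

**Lemma 6.** *If there is no obstruction, then $e_k(a)=0$ in $C$ for all $a\in\mathfrak a$.*

*Proof.* Let $q\in Z$ and $b\in Q$. Write $q=xy-z^2$ with linear forms $x,y,z$. As matrices over $C$, the elements $x,y,z$ are skew-symmetric and $b$ is symmetric. With a variable $s$ and $\varepsilon^2=0$, the $2n\times2n$ matrix
$$M=\begin{pmatrix}sx&1+s\varepsilon b+sz\\-1-s\varepsilon b+sz&sy\end{pmatrix}$$
is skew-symmetric. Its blocks commute, so $\det M=\det(1+s^2q+2s\varepsilon b)$. A power series in $s$ has at most one square root with constant term $1$. Hence
$$\pm\operatorname{Pf}M=1+\sum_{j\ge1}\Bigl(s^{2j}e_j(q)+2\varepsilon s^{2j-1}\,\partial_be_j(q)\Bigr),$$
where $\partial_b$ is the derivative in the direction $b$.

The left side has degree at most $n$ in $s$. Since $2k>n$, we get $e_k(q)=0$. If $n$ is even, then $2k-1>n$, so also $\partial_be_k(q)=0$. Thus the composite of $e_k:Q\to C$ with any linear functional on $C$ is either zero or an obstruction. By hypothesis it is zero, so $e_k$ vanishes on $Q$.

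In particular $e_k(\sum x_i^2)=0$ in $C$. By the universal property of $C$, we have $e_k(\sum Y_i^2)=0$ for any $d$ commuting skew-symmetric matrices $Y_i$ over any commutative $K$-algebra.

Given $a\in\mathfrak a$, write $a=\sum A_{ij}x_ix_j$, where $A$ is a symmetric $d\times d$ matrix of even polynomials. Using the binomial series, put
$$y_i=\sum_j\bigl((1+tA)^{1/2}\bigr)_{ij}\,x_j .$$
The $y_i$ are power series in $t$ whose coefficients are odd polynomials. So they define commuting skew-symmetric matrices over $C[[t]]$, and $\sum y_i^2=\sum x_i^2+ta$. Therefore $e_k(\sum x_i^2+ta)=0$. The coefficient of $t^k$ is $e_k(a)$. ∎

### 5.3. An obstruction gives a counterexample

**Lemma 7.** *If $P$ is an obstruction and $P(q)\ne0$, then $e_k(q)\ne0$ in $C$.*

*Proof.* Here $d\ge4$, so $(*)$ gives $p=0$ or $p>3n$. Note that $2k\le n+2$.

Let $\widetilde P$ be the symmetric $k$-linear form on $Q$ that restricts to $P$ on the diagonal. Let $E$ be the span of $x_1,\dots,x_d$. For $v\in E$, let $\hat v$ be the corresponding combination of the $X_i$, now regarded as a matrix over $S$. We will construct a linear functional $\ell$ on $S_{2k}^G$ such that

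* **(a)** $\ell\bigl(\operatorname{tr}(\hat v_1\hat v_2)\cdots\operatorname{tr}(\hat v_{2k-1}\hat v_{2k})\bigr)=\widetilde P(v_1v_2,\dots,v_{2k-1}v_{2k})$;
* **(b)** $\ell$ kills every product of traces of words in which some word has length at least $3$.

We then show that $\ell$ kills $J_{2k}^G$ but does not kill a lift of $e_k(q)$.

*Step 1: definition on contractions.* Take $2k$ matrices $Y_i$, and give $Y_i$ two *slots* $i$ and $i'$, its row and column index. A perfect matching $\pi$ of the $4k$ slots defines a contraction $T_\pi$. By (F4), these span $((M_n^*)^{\otimes 2k})^G$.

The edges of $\pi$ together with the edges $ii'$ form cycles. On skew-symmetric matrices, $T_\pi$ is, up to sign, a product of traces, one for each cycle.

Suppose that every cycle passes through exactly two matrices, giving pairs $\{i_1,j_1\},\dots,\{i_k,j_k\}$. Let $c$ be the number of pairs whose slots are matched as $ij,\ i'j'$. On skew-symmetric matrices, $T_\pi=(-1)^c\prod_\nu\operatorname{tr}(Y_{i_\nu}Y_{j_\nu})$. In this case put
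$$L_\pi(v_1,\dots,v_{2k})=(-1)^c\,\widetilde P(v_{i_1}v_{j_1},\dots,v_{i_k}v_{j_k}).$$
For all other $\pi$ put $L_\pi=0$. This rule is compatible with renumbering the matrices. Interchanging the slots $i$ and $i'$ in $\pi$ changes the sign of $L_\pi$.

*Step 2: every linear relation among the $T_\pi$ holds among the $L_\pi$.* By (F5), the relations are spanned by those of the following form. Choose disjoint sets of slots $\mathcal A=\{a_0,\dots,a_n\}$ and $\mathcal B=\{b_0,\dots,b_n\}$. If $n$ is odd, no slot is left over. If $n$ is even, two slots are left over, and we match them with each other. Let $\pi_\sigma$ match $a_\nu$ with $b_{\sigma(\nu)}$ for every $\nu$. The relation is $\sum_\sigma\operatorname{sgn}(\sigma)T_{\pi_\sigma}=0$. We must show that the multilinear form
$$F=\sum_\sigma\operatorname{sgn}(\sigma)L_{\pi_\sigma}$$
on $E^{2k}$ is zero.

The indices $i$ with no leftover slot fall into three classes: both slots in $\mathcal A$, both in $\mathcal B$, or one in each. Interchanging $i$ and $i'$ only changes the sign of $F$. So we may assume that in the third class the unprimed slot lies in $\mathcal A$.

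Exchanging two indices $i,j$ of the same class permutes the slots by $(i\,j)(i'\,j')$. These are two transpositions, each within $\mathcal A$ or within $\mathcal B$, so the alternating sum is unchanged. Thus **$F$ is symmetric in the arguments of each class**.

Since $(2k)!\neq0$ in $K$, it suffices to show that $F$ vanishes when the arguments in the three classes are equal to $x$, $y$ and $z$ respectively, for arbitrary $x,y,z\in E$. Let $Q_0$ be the space of quadratic forms in $x,y,z$. It is a linear subspace contained in $Z$.

* Let $n$ be odd. Each term of $F$ is $0$ or $\pm\widetilde P(q_1,\dots,q_k)$ with all $q_\nu\in Q_0$. This vanishes because $P$ vanishes on $Q_0$.
* Let $n$ be even. If the two leftover slots belong to one index, then every $L_{\pi_\sigma}$ is zero. Otherwise they belong to indices $i\ne j$, and each term is $0$ or $\pm\widetilde P(v_iv_j,q_2,\dots,q_k)$ with $q_2,\dots,q_k\in Q_0$. This vanishes because $\partial_{v_iv_j}P$ vanishes on $Q_0$.

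So $F=0$. Hence $v_1\otimes\dots\otimes v_{2k}\otimes T_\pi\mapsto L_\pi(v_1,\dots,v_{2k})$ defines a linear functional $L$ on $\bigl((E\otimes M_n^*)^{\otimes2k}\bigr)^G$.

*Step 3: descent to $S$.* The group $\Gamma=(\mathbb Z/2)^{2k}\rtimes\mathfrak S_{2k}$ acts on $(E\otimes M_n^*)^{\otimes2k}$ by permuting the factors and by $Y\mapsto-Y^t$ in each factor. The space of coinvariants is $S_{2k}$.

The action commutes with $G$, and $|\Gamma|\neq0$ in $K$. So $S_{2k}^G$ is the space of $\Gamma$-coinvariants of the $G$-invariants. By the end of Step 1, $L$ is $\Gamma$-invariant. It therefore descends to a functional $\ell$ on $S_{2k}^G$, which satisfies (a) and (b).

*Step 4: $\ell$ kills $J_{2k}^G$.* Consider the surjection
$$E^{\otimes2k}\otimes(\mathfrak g^*)^{\otimes(2k-1)}\to J_{2k},\qquad v_1\otimes\dots\otimes v_{2k}\otimes f\mapsto f([\hat v_1,\hat v_2],\hat v_3,\dots,\hat v_{2k}).$$
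The weights of its source have norm at most $2(2k-1)\le2n+2$, so the source is small. The kernel is therefore good, and the map is surjective on invariants.

By (F4), $J_{2k}^G$ is then spanned by products of traces containing a factor $\operatorname{tr}([\hat v_1,\hat v_2]w)$, where $w$ is a word. If $w$ is empty, this factor is zero. Otherwise it is a difference of traces of words of length at least $3$. By (b), $\ell(J_{2k}^G)=0$.

*Step 5: evaluation.* Write $q=\sum q_{ij}x_ix_j$, and put $\hat q=\sum q_{ij}X_iX_j\in M_n(S)$. Then $e_k(\hat q)\in S_{2k}^G$ lifts $e_k(q)$. In (2), every term except the first contains a factor $\tau(\hat q^{\,i})$ with $i\ge2$, and is killed by (b). By (a),
$$\ell\bigl(e_k(\hat q)\bigr)=\frac{P(q)}{2^k\,k!}\ne0.$$
By Step 4, $e_k(\hat q)\notin J$. ∎

This completes the proof of the theorem.

### Remarks

**The explicit counterexample.** Take $n=7$, $d=4$, $P=\det$ and $q=x_1^2+\dots+x_4^2$. By Newton's identities, $384\,e_4(q)$ is the invariant (1). Lemma 7 used only that $p=0$ or $p>3n$, so (1) is nonzero in $C$ for $p=0$ and for every prime $p\ge23$.

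**Non-reducedness.** The multiset of joint eigenvalues of commuting skew-symmetric matrices over $K$ is stable under negation. So $e_k(q)$ vanishes at every $K$-point of the commuting scheme and is nilpotent. Thus $C^G$ is not reduced in the cases where $\Phi$ fails to be injective. Our examples do not affect the restriction theorems for the reduced commuting variety.

**An independent check.** The Cachazo–Douglas–Seiberg–Witten conjecture concerns two odd supercommuting elements $X,Y$ of a simple complex Lie algebra. For $\mathfrak{so}_n$ it includes the statement $\operatorname{tr}(XY)^{n-3}\neq0$, obtained by Witten [W] and proved algebraically by Etingof [E]. Up to a nonzero scalar, $\operatorname{tr}(XY)^{k}$ is the value on odd elements of the multilinear invariant $\det(\operatorname{tr}X_iY_j)_{1\le i,j\le k}$, which vanishes on $\mathfrak t^{2k}$. So that result forces $\Phi$ to have a kernel for $d=2k$ whenever $n-3\ge k$. This inequality means $n\ge7$, the same threshold as in part 3. A related kernel element for $\mathfrak{so}_7$, with three even and two odd variables, was found by Chang and Lin; see [Ch, Theorem 1]. Neither result is used in our proofs.
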